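\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Asymptotic liftings between corona algebras]
{Asymptotic liftings of homomorphisms between corona algebras}
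\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove in ZFC that every *-homomorphism from the corona of a stable
C*-algebra into the corona of a stable exact C*-algebra lifts, up to
Murray--von Neumann equivalence, to an asymptotic morphism of the multiplier
algebras. It follows that *-homomorphisms from the Calkin algebra into such a
corona are classified up to homotopy by the projections of the underlying
algebra. In particular, two endomorphisms of the Calkin algebra are homotopic if
and only if they act in the same way on the Fredholm index.
\end{abstract}
\maketitle

Homomorphisms between coronas can be built by transfinite recursion, and then
they need not lift to homomorphisms of the multiplier algebras. We show that
asymptotic liftings exist without any assumption on the set theory or on the
homomorphism. We write $Q(B)=M(B)/B$ for the corona of $B$ and $\cQ=Q(\cK)$ for
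the Calkin algebra. Our results are collected in one statement, whose terms are
defined in \S\ref{S.Intro}.

\begin{thm}\label{T0}
Let $A$ and $B$ be stable C*-algebras, with $B$ exact, and let
$\Phi\colon Q(A)\to Q(B)$ be a *-homomorphism.
\begin{enumerate}
\item Up to equivalence, $\Phi$ lifts to an asymptotic morphism from $M(A)$ to
$M(B)$.
\item The map $K_0(A)\to K_0(B)$ induced by $\Phi$ sends classes of projections
to classes of projections.
\item If $A$ is the stabilization of a unital AF algebra, or if $A$ and $B$ are
stabilizations of unital Kirchberg algebras, then $\Phi$ is homotopic to a map
induced by a *-homomorphism from $A$ to $B$.
\end{enumerate}
For the Calkin algebra we have in addition:
\begin{enumerate}
\setcounter{enumi}{3}
\item The homotopy classes of *-homomorphisms $\cQ\to Q(B)$ correspond
bijectively to the Murray--von Neumann classes of projections in $B$.
\item Every endomorphism of $\cQ$ is homotopic to the $n$-fold amplification for
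a unique $n\in\bbN$. The two maps have the same KK-class on each separable unital
subalgebra, and are stably equivalent on each block-diagonal one.
\end{enumerate}
\end{thm}

\begin{proof}
Clause (1) is contained in Theorem~\ref{T.lift}, (2) is
Proposition~\ref{P.positive}, (3) and (4) form Theorem~\ref{T.homotopy}, and (5)
is Corollary~\ref{C.Calkin}.
\end{proof}

Farah and Hart \cite{FH} studied the saturation of coronas partly in order to
understand their automorphisms, including a possible K-theory reversing
automorphism of $\cQ$. The Continuum Hypothesis gives outer automorphisms of
$\cQ$ \cite{PW} and unital endomorphisms that vanish on $K_1$
\cite[Example~5.4]{Va}. Under forcing axioms all automorphisms of $\cQ$ are inner
\cite{Fa11}, all its endomorphisms are equivalent to amplifications \cite{Va},
and isomorphisms between coronas of separable algebras are trivial in a suitable
sense \cite{Vi}. Theorem~\ref{T0} is a ZFC counterpart of these lifting theorems.
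The examples just mentioned show that `homotopic' cannot be replaced with
`equivalent' in it.

The closest earlier work is Farah's recent theorem \cite{Fa26} that endomorphisms
of $\cQ$ act on $K_1(\cQ)$ by nonnegative integers, which solved the problem of
Brown, Douglas and Fillmore. This is the case $A=B=\cK$ of (2). Farah also proved
that automorphisms of $\cQ$ fix all semisplit extension classes, and recorded
Higson's question whether they fix all extension classes. We do not settle that
question. Clause (5) holds without a semisplitting, but for weaker equivalence
relations.

Our use of Kazhdan projections in tensor products with conjugate representations
comes from Wassermann \cite{Wa}, Manuilov--Thomsen \cite{MT} and
\cite[\S 5]{Fa26}. We use these projections to compress the whole multiplier
algebra, and we join consecutive compressions by unitaries.

\subsection*{Organization of the paper}
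Definitions and precise statements are in \S\ref{S.Intro}. Consequences of the
lifting theorem are derived in \S\ref{S.App}, and the theorem itself is proved in
\S\ref{S.Proofs}. The example in \S\ref{S.Limiting} shows that asymptotic liftings
do not determine extension classes. Some questions are asked in
\S\ref{S.Concluding}.

\section{Introduction}\label{S.Intro}

Tensor products are minimal, $0\in\bbN$, $H$ is the separable
infinite-dimensional Hilbert space, and $\pi$ denotes every quotient map onto a
corona. For a C*-algebra $D$ let
\[
\fa(D)=C_b([0,\infty),D)/C_0([0,\infty),D).
\]
It contains $D$ as the constant functions. An \emph{asymptotic morphism}
\cite{CH} from $E$ to $D$ is a family of maps $\varphi_t\colon E\to D$, for
$t\geq0$, such that each $t\mapsto\varphi_t(x)$ is bounded and norm-continuous
and the resulting map $\varphi\colon E\to\fa(D)$ is a *-homomorphism.

Let $E$ be unital. Two *-homomorphisms $\Phi,\Psi\colon E\to D$ are
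\emph{equivalent}, in symbols $\Phi\simeq\Psi$, if $\Psi=\Ad v\circ\Phi$ for some
$v\in D$ with $v^*v=\Phi(1)$. Homomorphisms are not assumed to be unital. For
separable $E$, the equivalence classes of injective *-homomorphisms $E\to\cQ$
form the (weak) Brown--Douglas--Fillmore semigroup $\Ext(E)$.

\begin{definition}
An \emph{asymptotic lifting} of a *-homomorphism $\Phi\colon E\to Q(B)$ is an
asymptotic morphism $\varphi_t\colon E\to M(B)$ such that
$\pi\circ\varphi_t=\Phi$ for all $t$.
\end{definition}

\begin{theorem}\label{T.lift}
If $A$ and $B$ are stable and $B$ is exact, then every *-homomorphism
$M(A)\to Q(B)$ is equivalent to one that has an asymptotic lifting.
\end{theorem}

The proof is in \S\ref{S.lift}. The lifting is defined on all of $M(A)$ at once.
If the homomorphism vanishes on $A$, then its lifting restricts to an asymptotic
morphism from $A$ to $B$. The form of the domain matters: some extensions of
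separable algebras by $\cK$ have no asymptotic lifting even after another
extension is added to them \cite{MT}.

Two *-homomorphisms into $Q(B)$ are \emph{homotopic} if they are the evaluations
at $0$ and $1$ of a *-homomorphism into $Q(C([0,1],B))$. This is the usual
homotopy of extensions. The multipliers of $C([0,1],B)$ are the bounded strictly
continuous functions from $[0,1]$ to $M(B)$.

Suppose $B$ is stable. Writing it as $B\otimes\cK(L^2[0,\infty))$ and using
translations, we obtain a strictly continuous path of isometries $y_t\in M(B)$
with
\begin{equation}\label{E.y}
y_0=1,\qquad \lim_{t\to\infty}\|y_t^*b\|=0\quad\text{for all }b\in B,
\end{equation}
and an isometry $y'$ whose range is orthogonal to that of $y_1$. It follows that
equivalent maps into $Q(B)$ are homotopic. Indeed, let $\Psi=\Ad v\circ\Phi$. The
path $(y_t)_{t\leq1}$, followed by $\cos s\,\pi(y_1)\Phi(1)+\sin s\,\pi(y')v$ for
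$0\leq s\leq\frac\pi2$, joins $\Phi$ to $\Ad\pi(y')\circ\Psi$. The same argument
joins $\Psi$ to this map.

Fix isometries $c_i\in M(B)$, for $i\in\bbN$, with $\sum_ic_ic_i^*=1$ strictly.
Let $A=A_0\otimes\cK$ with $A_0$ unital, and let $\beta_0\colon A_0\to B$ be a
*-homomorphism. The formula
\[
\beta(a\otimes e_{il})=c_i\beta_0(a)c_l^*
\]
defines a *-homomorphism from $A$ to $B$. It extends to
$\beta\colon M(A)\to M(B)$, with $\beta(A)B$ dense in $\beta(1)B$. We call the
induced map $\dot\beta\colon Q(A)\to Q(B)$ \emph{standard}. If $A_0=\bbC$ and
$\beta_0(1)=p$, we denote it by $\Phi_p$. If moreover $B=\cK$ and $p$ has rank
$n$, it is the \emph{$n$-fold amplification}.

\begin{theorem}\label{T.homotopy}
Let $B$ be stable and exact.
\begin{enumerate}
\item Assume that $A_0$ is a separable unital AF algebra, or that $A_0$ is a
unital Kirchberg algebra and $B$ is the stabilization of a unital Kirchberg
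algebra. Then every *-homomorphism $Q(A_0\otimes\cK)\to Q(B)$ is homotopic to a
standard one.
\item The maps $\Phi_p,\Phi_q\colon\cQ\to Q(B)$ are homotopic if and only if $p$
and $q$ are Murray--von Neumann equivalent.
\end{enumerate}
\end{theorem}

Part (1) is proved in \S\ref{S.homotopy} and part (2) at the end of
\S\ref{S.lift}. The invariant in (2) is finer than K-theory, as the case
$B=C(X)\otimes\cK$ shows.

\begin{corollary}
For a compact Hausdorff space $X$, the homotopy classes of *-homomorphisms
$\cQ\to Q(C(X)\otimes\cK)$ correspond bijectively to the isomorphism classes of
complex vector bundles over $X$. \qed
\end{corollary}

\section{Applications}\label{S.App}

\subsection{K-theory}
For stable $A$ the algebra $M(A)$ has zero K-theory, so the index map identifies
$K_1(Q(A))$ with $K_0(A)$.

\begin{prop}\label{P.positive}
Let $A$, $B$ and $\Phi$ be as in Theorem~\ref{T0}. Then
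$\Phi_*\colon K_0(A)\to K_0(B)$ sends classes of projections to classes of
projections.
\end{prop}

\begin{proof}
Equivalent maps agree on K-theory, so by Theorem~\ref{T.lift} we may assume that
$\Phi\circ\pi$ has an asymptotic lifting $\varphi$. Let $N$ be the algebra of
those $f\in C_b([0,\infty),M(B))$ for which $\pi\circ f$ is constant, taken modulo
$C_0([0,\infty),B)$. It is an extension of $Q(B)$ by $\fa(B)$. Both
$\varphi\colon M(A)\to N$ and the inclusion $M(B)\to N$ are morphisms of
extensions. By naturality of the index map, for a projection $p\in A$ the image
of $\Phi_*[p]$ in $K_0(\fa(B))$ is $[\varphi(p)]$.

A projection over the unitization of $\fa(B)$ is represented for large $t$ by a
continuous path of projections. Evaluation at large $t$ therefore gives a left
inverse to $K_0(B)\to K_0(\fa(B))$. Hence $\Phi_*[p]$ is the class of a
projection close to $\varphi_t(p)$ for large $t$.
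\end{proof}

\subsection{Homotopies}\label{S.homotopy}
The next lemma says that control of an asymptotic lifting on one corner of the
ideal is enough. The relations \eqref{E.V} in its proof express asymptotic
Murray--von Neumann equivalence, as in \cite{Ga}.

\begin{lemma}\label{L.homotopy}
Let $A=A_0\otimes\cK$ with $A_0$ unital, let $A\subseteq E\subseteq M(A)$ be a
unital C*-subalgebra, and let $B$ be stable. Let $\theta\colon E/A\to Q(B)$ be a
*-homomorphism and $\varphi$ an asymptotic lifting of $\theta\circ\pi$. Assume
that $a\mapsto\varphi(a\otimes e_{00})$ is equivalent in $\fa(B)$ to a
*-homomorphism $\beta_0\colon A_0\to B$. Then
\begin{enumerate}
\item $\theta$ is homotopic to the restriction of $\dot\beta$ to $E/A$, and
\item $(0\oplus\theta)\circ\pi$ has an asymptotic lifting
$\psi_t\colon E\to M_2(M(B))$ such that $\psi_t(a)\to\beta(a)\oplus0$ in norm for
all $a\in A$.
\end{enumerate}
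\end{lemma}

\begin{proof}
Write $e_{il}$ for $1\otimes e_{il}$. There is $\xi\in\fa(B)$ such that
$\xi^*\xi=\beta(e_{00})$ and
$\xi\beta(a\otimes e_{00})\xi^*=\varphi(a\otimes e_{00})$ for $a\in A_0$. Put
$\xi_i=\varphi(e_{i0})\xi\beta(e_{0i})$. Any finitely many of the equations
\[
V\beta(e_{ii})=\xi_i=\varphi(e_{ii})V\qquad(i\in\bbN)
\]
are satisfied by a partial isometry $\sum_{i\leq m}\xi_i$. The algebra
$\fa(M(B))$ is the corona of the $\sigma$-unital algebra $C_0([0,\infty),M(B))$,
and so it is countably degree-1 saturated \cite[Theorem~1.4]{FH}. Hence one
contraction $V\in\fa(M(B))$ satisfies all the equations. Checking on the elements
$a\otimes e_{il}$ we obtain, for all $a\in A$,
\begin{equation}\label{E.V}
V\beta(a)=\varphi(a)V,\qquad V^*V\beta(a)=\beta(a),\qquad
VV^*\varphi(a)=\varphi(a).
\end{equation}
Represent $V$ by contractions $V_t$. Replacing $V_t$ with $V_t\beta(h_t)$, where
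$(h_t)$ is a continuous approximate unit of $A$, preserves \eqref{E.V}. We may
therefore assume $V_t=V_t\beta(1)\in B$.

With $y_t$ as in \eqref{E.y}, define isometric columns $w_t$ and maps $\eta_t$ by
\[
w_t=\begin{pmatrix}V_t^*\\ y_t(1-V_tV_t^*)^{1/2}\end{pmatrix},\qquad
\eta_t(x)=w_t\varphi_t(x)w_t^*,\qquad \eta_\infty(x)=\beta(x)\oplus0 .
\]
By \eqref{E.V}, $w_tV_t\beta(a)$ converges in norm to the column $(\beta(a),0)$,
and $\varphi(a)=V\beta(a)V^*$. Factoring $a$ as a product, we see that
$\eta_t(a)\to\eta_\infty(a)$ in norm. Thus $\eta(a)\in C([0,\infty],M_2(B))$ for
$a\in A$.

For $x\in E$ the path $\eta_t(x)$ is strictly continuous on $[0,\infty)$. To check
continuity at $\infty$, let $\zeta$ be a column over $B$. If
$\zeta=(\beta(a)b,0)$, then $\eta_t(x)\zeta\to(\beta(xa)b,0)$, because
$\varphi(x)V\beta(a)=\varphi(xa)V=V\beta(xa)$. If $\zeta=((1-\beta(1))b,b')$,
then $w_t^*\zeta\to0$ and $\eta_\infty(x)\zeta=0$. Such columns span a dense
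subspace, and the same applies to $x^*$. Hence $\eta_t(x)\to\eta_\infty(x)$
strictly.

Since $w_t^*w_t=1$, the errors in multiplicativity, linearity and preservation of
adjoints of $\eta$ belong to $C_0([0,\infty),M_2(B))$. So $\eta$ induces a
homotopy from $0\oplus\theta$ to $\dot\beta\oplus0$. Equivalent maps are
homotopic, and (1) follows. For (2) use the same formulas with $1$ in place of
$y_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.homotopy}\,(1)]
By Theorem~\ref{T.lift} and Lemma~\ref{L.homotopy}, it suffices to show that each
asymptotic morphism $\alpha$ from $A_0$ to $B$ is equivalent in $\fa(B)$ to a
*-homomorphism into $B$.

Let $A_0=\overline{\bigcup_{n\geq1}A_n}$, with the $A_n$ increasing and
finite-dimensional. By stability of matrix units, $\alpha|_{A_n}$ is represented
on some $[T_n,\infty)$ by a continuous path of *-homomorphisms $\alpha^n_t$. We
take $T_n\uparrow\infty$. After increasing $T_{n+1}$ and conjugating by unitaries
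that tend to $1$, we may assume that $\alpha_t^{n+1}$ extends $\alpha_t^n$. A
continuous path of *-homomorphisms on a finite-dimensional algebra is implemented
by a continuous path of unitaries in the unitization of $B$. We can therefore
choose a continuous unitary path $u_t$ such that $\Ad u_t^*\circ\alpha^n_t$ is
constant on $[T_n,T_{n+1}]$ for every $n$. It is then constant on $[T_n,\infty)$,
and these constants combine to the required *-homomorphism.

In the Kirchberg case we use a theorem of Phillips \cite[\S 2.3]{Ph}: if $A_0$ is
separable, nuclear, simple and unital and $D$ is unital, then every full
asymptotic morphism from $A_0$ to $\cK\otimes\mathcal O_\infty\otimes D$ is
asymptotically unitarily equivalent to a *-homomorphism. Here `full' means that
the projections close to $\alpha_t(1)$ are full. Our $B$ has this form and is
simple, so $\alpha$ is either zero or full.
\end{proof}

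\subsection{The Calkin algebra}
Let $D\subseteq\cQ$ be a unital C*-subalgebra, $\iota$ its inclusion, and
$E=\pi^{-1}(D)$. We say that $\theta\colon D\to\cQ$ has a \emph{lifting of
multiplicity $n$} if $\theta\circ\pi\colon E\to\cQ$ has an asymptotic lifting
$\varphi$ such that $\varphi_t(e_{00})$ is close to a projection of rank $n$ for
large $t$. We call $D$ \emph{block-diagonal} if there are finite rank projections
$0=r_0\leq r_1\leq\cdots$, increasing to $1$, such that
$x-\sum_l(r_{l+1}-r_l)x(r_{l+1}-r_l)$ is compact for all $x\in E$. For separable
$D$ this says that the extension $\iota$ is quasidiagonal. The next proof uses the
familiar device of summing along a homotopy (cf.\ \cite{Da}).

\begin{prop}\label{P.stable}
Assume $D$ is separable and $\theta\colon D\to\cQ$ has a lifting of multiplicity
$n$. Let $n\iota$ be the sum of $n$ copies of $\iota$. Then $\theta$ is homotopic
to $n\iota$, and $[\theta]=n[\iota]$ in $KK(D,\cQ)$. If $D$ is block-diagonal,
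then $\theta\oplus\mu\simeq n\iota\oplus\mu$ for some *-homomorphism
$\mu\colon D\to\cQ$.
\end{prop}

\begin{proof}
The first assertion is Lemma~\ref{L.homotopy}\,(1). By part (2) of that lemma,
after passing to an equivalent map we have an asymptotic lifting $\psi$ with
$\psi_t(k)\to\beta(k)$ for $k\in\cK$. Here $\beta$ is the sum of $n$ copies of the
identity representation of $\cB(H)$ and a zero representation. Choose
$t_i\uparrow\infty$ so that $\psi_{t_{i+1}}(x)-\psi_{t_i}(x)\to0$ for all $x$ in a
countable dense subset of $E$. Define *-homomorphisms from $E$ into the Calkin
algebra of $H\otimes\ell^2(\bbN)$ by
\[
\textstyle\sigma(x)=\pi(\bigoplus_i\beta(x)),\qquad
\sigma'(x)=\pi(\bigoplus_i\psi_{t_i}(x)).
\]
They agree on $\cK$, and both commute with the image $S$ of the shift on
$\ell^2(\bbN)$. With $p=1-SS^*$, the maps $p\sigma'$ and $p\sigma$ induce $\theta$
and $n\iota$ in the corner determined by $p$.

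In $C^*(\sigma(E),\sigma'(E),S)$ the closed span of $\sigma(\cK)C^*(S)$ is an
ideal. Let $J$ be its annihilator. It contains $p$ and every
$\sigma'(x)-\sigma(x)$. So $\sigma'$ and $\sigma$ induce *-homomorphisms
$D\to M(J)$ that agree modulo $J$, and define a class $\chi\in KK(D,J)$. Cutting
by $p$ and $1-p$ splits $\chi$ into two summands. The first is
$[p\sigma']-[p\sigma]$, and $S$ identifies the second with $\chi$. Hence
$[p\sigma']=[p\sigma]$, which gives $[\theta]=n[\iota]$.

Now let $(r_l)$ witness that $D$ is block-diagonal. Then $[r_l,x]\to0$ for
$x\in E$. For fixed $l$ we have $(\psi_t(x)-\beta(x))\beta(r_l)\to0$. Choose
$l(i)\to\infty$, with $l(0)=0$ and $l(i+1)-l(i)\in\{0,1\}$, so slowly that
$(\psi_{t_i}(x)-\beta(x))\beta(r_{l(i)})\to0$ on the dense subset. Put
\[
\textstyle h=\pi\bigl(\bigoplus_i(1-\beta(r_{l(i)}))\bigr),\qquad
h'=S^*hS\leq h .
\]
Then $h$ commutes with $\sigma$, annihilates $\sigma(\cK)$, and satisfies
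$\sigma'(x)(1-h)=\sigma(x)(1-h)$. It therefore commutes with $\sigma'$. All of
this holds for $h'$ as well. Let $\mu$ be the map on $D$ induced by $h'\sigma'$.
We have two orthogonal decompositions
\[
p\sigma'+S(h'\sigma')S^*=h\sigma'=(h-h')\sigma+h'\sigma' .
\]
The operator $Y\zeta=\sum_i\beta(r_{l(i+1)}-r_{l(i)})\zeta\otimes\delta_i$
satisfies $Y^*Y=\beta(1)$ and $\pi(YY^*)=h-h'$. By block-diagonality,
$\pi(Y)^*\sigma(x)\pi(Y)=\pi(\beta(x))$. Hence $(h-h')\sigma$ induces a map
equivalent to $n\iota$, and $\theta\oplus\mu\simeq n\iota\oplus\mu$.
\end{proof}

\begin{corollary}\label{C.Calkin}
Let $\Phi$ be an endomorphism of $\cQ$ that acts on $K_1(\cQ)=\bbZ$ as
multiplication by $n$. Then $n\geq0$, and $\Phi$ is homotopic to the $n$-fold
amplification and to no other. For every separable unital $D\subseteq\cQ$, the
conclusions of Proposition~\ref{P.stable} hold for $\theta=\Phi|_D$.
\end{corollary}

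\begin{proof}
By Theorem~\ref{T.lift}, a map equivalent to $\Phi$ has a lifting of some
multiplicity. By the proof of Proposition~\ref{P.positive} this multiplicity is
$n$. Apply Lemma~\ref{L.homotopy}, Theorem~\ref{T.homotopy}\,(2) and
Proposition~\ref{P.stable}.
\end{proof}

\section{Proofs}\label{S.Proofs}

\subsection{A self-similar representation}
The group $\Gamma=\bbZ^3\rtimes SL_3(\bbZ)$ has property (T)
\cite[\S 1.7]{BHV}. Fix a finite generating set $F$ and $0<\kappa\leq1$ such
that, in every unitary representation, the spectrum of
$\sum_{\gamma\in F}(1-\re\gamma)$ is included in $\{0\}\cup[\kappa,\infty)$. The
kernel of this operator is the space of invariant vectors. Fix also a continuous
$f\colon[0,\infty)\to[0,1]$ with $f(0)=1$ that vanishes on $[\kappa/2,\infty)$.

For $j\geq1$ let $O_j$ be the set of characters of $\bbZ^3$ of order exactly
$2^j$. Put $G_j=\ell^2(O_j)$ and $G=\bigoplus_jG_j$, and let $z_j$ be the
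projection onto $G_j$. Define a representation $\rho=\bigoplus_j\rho_j$ of
$\Gamma$ by
\[
\rho(v)\delta_\chi=\chi(v)\delta_\chi,\qquad
\rho(g)\delta_\chi=\delta_{\chi\circ g^{-1}}
\qquad(v\in\bbZ^3,\ g\in SL_3(\bbZ)).
\]
Since $SL_3(\bbZ)$ acts transitively on $O_j$, each $\rho_j$ is irreducible. The
dimensions $d_j=7\cdot8^{j-1}$ are distinct. We use bars for conjugate spaces and
operators. By Schur's lemma, the invariant vectors of $\rho\otimes\bar\rho_j$ are
the multiples of
\[
\textstyle\Omega_j=d_j^{-1/2}\sum_{\chi\in O_j}\delta_\chi\otimes\bar\delta_\chi .
\]

The isometry $s\delta_\chi=8^{-1/2}\sum_{\eta^2=\chi}\delta_\eta$ maps $G_j$ into
$G_{j+1}$ and satisfies $\rho(2v,g)s=s\rho(v,g)$. Also, $s^*\rho(v)s=0$ for
$v\in\bbZ^3\setminus2\bbZ^3$. Let $s_1,\dots,s_8$ be the isometries $\rho(v)s$,
for $v\in\{0,1\}^3$. Their ranges are orthogonal, and counting dimensions gives
$\sum_is_iz_js_i^*=z_{j+1}$. In other words,
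\begin{equation}\label{E.Omega}
\textstyle 8^{-1/2}\sum_i(s_i\otimes\bar s_i)\Omega_j=\Omega_{j+1}.
\end{equation}
The set $\{0,1\}^3$ represents the left cosets of $2\bbZ^3\rtimes SL_3(\bbZ)$ in
$\Gamma$. So for each $\gamma\in\Gamma$ there are a permutation $i\mapsto i'$ and
elements $\gamma_i\in\Gamma$ with
\begin{equation}\label{E.self}
\rho(\gamma)s_i=s_{i'}\rho(\gamma_i).
\end{equation}

\begin{lemma}\label{L.universal}
Assume $C$ is a C*-algebra that contains $\cB(\bar G)$ unitally, and
$\Theta\colon\cB(G)\to C$ is a *-homomorphism whose range commutes with
$\cB(\bar G)$. Let
\[
U_\gamma=\Theta(\rho(\gamma))\bar\rho(\gamma),\quad
P=f\Bigl(\sum_{\gamma\in F}(1-\re U_\gamma)\Bigr),\quad
R=8^{-1/2}\sum_i\Theta(s_i)\bar s_i .
\]
Then $P$ is a projection, $P\leq\Theta(1)=R^*R$, and $PRP=RP$.
\end{lemma}

\begin{proof}
The $U_\gamma$ form a unitary representation in the corner of $\Theta(1)$, and $P$
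is the projection onto its invariant vectors. Orthogonality of the ranges of the
$s_i$ gives $R^*R=\Theta(1)$. By \eqref{E.self},
\[
\textstyle U_\gamma RP=8^{-1/2}\sum_i\Theta(s_{i'})\bar s_{i'}U_{\gamma_i}P=RP
\]
for all $\gamma$. Hence $PRP=RP$.
\end{proof}

\subsection{Exact algebras}
Exactness of $B$ enters through the fact that the kernel of
$B\otimes\cB(\bar G)\to B\otimes Q(\cK(\bar G))$ is $B\otimes\cK(\bar G)$. It
passes to subalgebras, to matrix algebras and to $C([0,1],B)$ (see \cite{BO}).
The estimate for matrices below is a form of \cite[Claim~5.1]{Fa26}, proved by a
Cauchy--Schwarz argument as in \cite{Pi}.

\begin{lemma}\label{L.escape}
Let $B$ be exact and let $u_\gamma\in M(B)$, for $\gamma\in F$, be arbitrary
contractions. Put
$\Delta=\sum_{\gamma\in F}(1-\re(u_\gamma\otimes\bar\rho(\gamma)))$. Then
$(b\otimes1)f(\Delta)\in B\otimes\cK(\bar G)$ for all $b\in B$.
\end{lemma}

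\begin{proof}
Suppose first that the $u_\gamma$ are $r\times r$ matrices. View a unit vector in
$\bbC^r\otimes\bar G_j$ as an operator $T\colon G_j\to\bbC^r$ with
$\Tr(T^*T)=1$, and let $T=Wh$ be its polar decomposition. Fix $\gamma$ and write
$a=W^*u_\gamma W$ and $g=\rho_j(\gamma)$. Then
\begin{align*}
|\langle u_\gamma Tg^*,T\rangle|=|\Tr(hahg^*)|
&\leq\|h^{1/2}ah^{1/2}\|_2\,\|h^{1/2}gh^{1/2}\|_2\\
&\leq\langle ghg^*,h\rangle^{1/2}\leq\tfrac12(1+\langle ghg^*,h\rangle).
\end{align*}
Only the scalars are invariant under conjugation by $\rho_j$, and $h$ has rank at
most $r$. Summing over $\gamma$ we obtain
\[
\langle\Delta T,T\rangle\geq\frac\kappa2\Bigl(1-\frac{(\Tr h)^2}{d_j}\Bigr)
\geq\frac\kappa2\Bigl(1-\frac r{d_j}\Bigr).
\]
So the image of $\Delta$ in $M_r\otimes Q(\cK(\bar G))$ is at least $\kappa/2$.

In general, represent $M(B)$ faithfully and compress to finite-dimensional
subspaces. This shows that the image of $\Delta$ in $M(B)\otimes Q(\cK(\bar G))$
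is at least $\kappa/2$. Thus $(b\otimes1)f(\Delta)$ is an element of
$B\otimes\cB(\bar G)$ that vanishes in $B\otimes Q(\cK(\bar G))$, and exactness
applies.
\end{proof}

The next lemma implies a negative answer to Kirchberg's embedding problem, and no
priority is claimed for it. To the author's recollection, a negative answer based
on the same group and its doubling endomorphism was announced by OpenAI in 2026.

\begin{lemma}\label{L.none}
If $D_n$, for $n\in\bbN$, are nonzero unital exact C*-algebras, then there is no
unital *-homomorphism $\Theta\colon\cB(G)\to\prod_nD_n/\bigoplus_nD_n$.
\end{lemma}

\begin{proof}
Assume otherwise. Composing with an infinite amplification of $\cB(G)$, we may
assume $\Theta(z_1)\neq0$. Lift $\Theta(\rho(\gamma))$ and $\Theta(s_i)$ to
sequences of contractions. Use their $n$th terms in the formulas of
Lemma~\ref{L.universal} to define $P(n)$ and $R(n)$ in $D_n\otimes\cB(\bar G)$.
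That lemma, applied in the reduced product of these algebras, shows that
\begin{equation}\label{E.errors}
P(n)^2-P(n),\qquad R(n)^*R(n)-1,\qquad (1-P(n))R(n)P(n)
\end{equation}
tend to $0$. The element $P(n)$ commutes with each $1\otimes\bar z_j$. Let
$P_j(n)=P(n)(1\otimes\bar z_j)$. The sequence $(P_1(n))_n$ represents the image
under $\Theta\otimes\id$ of the projection onto $\bbC\Omega_1$, which is nonzero.

Fix $n$ such that $\|P_1(n)\|>1/2$ and the elements \eqref{E.errors} have norm
less than $0.01$, and omit $n$ from the notation. Each $\|P_j\|$ is either below
$0.02$ or above $0.98$. Since $\bar s_i\bar z_j=\bar z_{j+1}\bar s_i$,
\[
1.01\|P_{j+1}\|\geq\|P_{j+1}RP_j\|\geq\|RP_j\|-0.01\geq0.99\|P_j\|-0.01 .
\]
By induction $\|P_j\|>0.98$ for all $j$. But Lemma~\ref{L.escape}, with $B=D_n$
and $b=1$, gives $\|P_j\|\to0$.
\end{proof}

\subsection{The lifting}\label{S.lift}

\begin{proof}[Proof of Theorem~\ref{T.lift}]
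Let $\Phi\colon M(A)\to Q(B)$ be a *-homomorphism. Since $A$ is stable, there are
isometries $t_\chi\in M(A)$, for $\chi\in\bigcup_jO_j$, with
$\sum_\chi t_\chi t_\chi^*=1$ strictly. The matrix units $t_\chi t_\eta^*$
determine a unital *-homomorphism $z\mapsto\hat z$ from $\cB(G)$ to $M(A)$. Its
range commutes with that of $x\mapsto x^\infty=\sum_\chi t_\chi xt_\chi^*$.
Consider the columns
\[
\textstyle V_j=d_j^{-1/2}\sum_{\chi\in O_j}t_\chi\otimes\bar\delta_\chi
\]
over $M(A)$. We have $V_j^*V_j=1$, and $V_jV_j^*$ is the image in
$M(A)\otimes\cB(\bar G_j)$ of the projection onto $\bbC\Omega_j$. By the
definition of $x^\infty$ and \eqref{E.Omega},
\begin{equation}\label{E.columns}
\textstyle(x^\infty\otimes1)V_j=V_jx,\qquad
8^{-1/2}\sum_i(\hat s_i\otimes\bar s_i)V_j=V_{j+1}.
\end{equation}
Let $w_j$ be the column over $Q(B)$ obtained by applying $\Phi$ to the entries of
$V_j$. Then $w_j^*w_j=\Phi(1)$.

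Choose contractions $u_\gamma$ and $v_i$ in $M(B)$ that lift
$\Phi(\widehat{\rho(\gamma)})$ and $\Phi(\hat s_i)$. For each $x\in M(A)$ choose
any lift $\tilde x\in M(B)$ of $\Phi(x^\infty)$. We work in the algebra
$\cS=M(B)\otimes\cB(\bar G)$, with its ideals
\[
\cJ=B\otimes\cB(\bar G)\supseteq\cJ_0=B\otimes\cK(\bar G),
\]
and we put
\[
P=f\Bigl(\sum_{\gamma\in F}(1-\re(u_\gamma\otimes\bar\rho(\gamma)))\Bigr),
\qquad R=8^{-1/2}\sum_iv_i\otimes\bar s_i .
\]
The algebras $Q(B)$ and $\cB(\bar G)$ map into $\cS/\cJ$ with commuting ranges. So
the conclusions of Lemma~\ref{L.universal} hold modulo $\cJ$. Also,
$x\mapsto\tilde x\otimes1$ is a *-homomorphism modulo $\cJ$ whose range commutes
with $P$ and $R$ modulo $\cJ$.

Lemma~\ref{L.escape} gives $\cJ P\subseteq\cJ_0$. In particular
$(P^2-P)P\in\cJ_0$. As $P$ is self-adjoint, it is a projection modulo $\cJ_0$.
Consequently,
\begin{equation}\label{E.upgrade}
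y\in\cS\text{ and }yP\in\cJ\quad\text{imply}\quad yP\in\cJ_0 .
\end{equation}

For sequences of matrices over $M(B)$, write $a_j\approx b_j$ if every $a_j-b_j$
has entries in $B$ and $\|a_j-b_j\|\to0$. The element $P$ commutes with each
$1\otimes\bar z_j$, and its blocks $P_j\in M(B)\otimes\cB(\bar G_j)$ satisfy
$P_j^2\approx P_j$. For all large $j$, functional calculus gives projections
$q_j\approx P_j$. From now on only large $j$ are considered. Let
\[
\varphi_j(x)=q_j(\tilde x\otimes1)q_j,\qquad T_j=q_{j+1}Rq_j .
\]
Apply \eqref{E.upgrade} to the relations that hold modulo $\cJ$, and multiply on
the right by $1\otimes\bar z_j$. With $y$ equal to $(1-P)(\tilde x\otimes1)$,
$(1-P)R$, $R^*R-1$ and $[R,\tilde x\otimes1]$, this gives
\begin{equation}\label{E.relations}
\begin{gathered}
(\tilde x\otimes1)q_j\approx\varphi_j(x),\qquad Rq_j\approx T_j,\\
T_j^*T_j\approx q_j,\qquad T_j\varphi_j(x)\approx\varphi_{j+1}(x)T_j .
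\end{gathered}
\end{equation}
In the same way, $\varphi_j(1)\approx q_j$, and $\varphi_j$ is multiplicative,
linear and *-preserving up to $\approx$. Modulo matrices over $B$, the description
of $V_jV_j^*$ and \eqref{E.columns} give
\begin{equation}\label{E.symbols}
\pi(q_j)=w_jw_j^*,\qquad \pi(\varphi_j(x))=w_j\Phi(x)w_j^*,\qquad
\pi(T_j)=w_{j+1}w_j^* .
\end{equation}

Let $W_j=T_j(T_j^*T_j)^{-1/2}$, with the inverse taken in the corner of $q_j$.
Then $W_j\approx T_j$ and $W_j^*W_j=q_j$. We claim that the projection
\[
r_j=q_{j+1}-W_jW_j^*
\]
is zero for all large $j$. By \eqref{E.symbols} its entries are in $B$, so
$D_j=r_j(B\otimes\cB(\bar G_{j+1}))r_j$ is unital and exact. By
\eqref{E.relations}, $r_j\varphi_{j+1}(x)W_j\to0$ for all $x$. Applying this to
$x$ and $x^*$ gives $[r_j,\varphi_{j+1}(x)]\to0$. If infinitely many $r_j$ were
nonzero, then $z\mapsto(r_j\varphi_{j+1}(\hat z)r_j)_j$ would define a unital
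*-homomorphism from $\cB(G)$ into the reduced product of the corresponding $D_j$.
This contradicts Lemma~\ref{L.none} and proves the claim.

Fix $k$ such that $W_j$ is defined and $r_j=0$ for all $j\geq k$. Put $Y_k=q_k$,
$Y_{j+1}=W_jY_j$ and $\psi_j(x)=Y_j^*\varphi_j(x)Y_j$. All $\psi_j$ take values in
$M(B)\otimes\cB(\bar G_k)$, and $\|\psi_j(x)\|\leq\|\tilde x\|$. Since
$Y_jY_j^*=q_j$, they are multiplicative, linear and *-preserving up to $\approx$.
By \eqref{E.relations} and \eqref{E.symbols},
\[
\psi_{j+1}(x)\approx\psi_j(x),\qquad \pi(\psi_j(x))=w_k\Phi(x)w_k^* .
\]
Linear interpolation between consecutive $\psi_j$ therefore gives an asymptotic
lifting of $\Ad w_k\circ\Phi$. Finally, let $c$ be a row of $d_k$ isometries in
$M(B)$ with orthogonal ranges. Conjugating by $c$ we obtain an asymptotic lifting
of $\Ad(\pi(c)w_k)\circ\Phi$, and this map is equivalent to $\Phi$.
\end{proof}

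\begin{proof}[Proof of Theorem~\ref{T.homotopy}\,(2)]
If $p$ and $q$ are equivalent then so are $\Phi_p$ and $\Phi_q$, and hence they
are homotopic.

For the converse, fix the isometries $t_\chi\in\cB(H)$. Given
$\Phi\colon\cQ\to Q(B)$, apply the construction above to $\Phi\circ\pi$. For large
$j$, the element $\varphi_j(e_{00})$ is close to a projection over $B$. The
Murray--von Neumann class $m(\Phi)$ of this projection does not depend on $j$,
since $\psi_{j+1}(e_{00})\approx\psi_j(e_{00})$.

It does not depend on the lifts either. If $P'$ and $\varphi_j'$ arise from other
lifts, then $P-P'\in\cJ$, so
\[
(P-P')^2=(P-P')P-(P-P')P'\in\cJ_0 .
\]
Hence $P-P'\in\cJ_0$ and $\varphi_j(x)\approx\varphi_j'(x)$.

For $\Phi_p=\dot\beta$ we may take all lifts to be given by $\beta$. Then
$\varphi_j(x)=\beta(V_j)\beta(x)\beta(V_j)^*$, and so $m(\Phi_p)=[p]$. Now let
$\Psi\colon\cQ\to Q(C([0,1],B))$ be a homotopy from $\Phi_p$ to $\Phi_q$. The
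algebra $C([0,1],B)$ is stable and exact, and lifts for $\Psi$ evaluate to lifts
for its endpoints. So $m(\Psi)$ is represented by a norm-continuous path of
projections over $B$ whose endpoints have the classes $[p]$ and $[q]$. These
classes are therefore equal.
\end{proof}

\section{Limiting examples}\label{S.Limiting}

By Corollary~\ref{C.Calkin}, an automorphism of $\cQ$ has, up to equivalence, a
lifting of multiplicity one. One might hope to deduce that it is inner on a given
separable subalgebra by using this lifting on a larger separable subalgebra. The
following shows that the lifting alone does not suffice.

\begin{theorem}\label{T.example}
There is a separable, unital, block-diagonal $D_0\subseteq\cQ$ with the following
property. For every separable $D$ with $D_0\subseteq D\subseteq\cQ$ there is an
injective *-homomorphism $\theta\colon D\to\cQ$ that has a lifting of multiplicity
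one, but whose restriction to $D_0$ is not equivalent to the inclusion.
\end{theorem}

With Proposition~\ref{P.stable} this gives the following.

\begin{corollary}
The semigroup $\Ext(D_0)$ does not have cancellation. \qed
\end{corollary}

The map $\theta$ will be the inclusion twisted by the Bott projection of two
almost commuting unitaries, an obstruction that goes back to \cite{Vo}.

\subsection{The algebra $D_0$}
For a prime $p\geq5$ the matrix $\operatorname{diag}(2,2,1/4)$ is not conjugate to
its inverse in $SL_3(\mathbb F_p)$. So this perfect group has an irreducible
representation that is not equivalent to its conjugate. Take tensor products of
one or the other over the first $2n$ such primes. This gives $4^n$ pairwise
inequivalent irreducible representations of $SL_3(\bbZ)$, and hence of $\Gamma$,
of a common dimension $m_n$. The sequence $m_n$ is strictly increasing.

Let $X_n=\{0,1\}^n$ and $Y_n=X_n\times X_n$, and index these representations as
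$\tau_y$, for $y\in Y_n$. Put $Y=\bigsqcup_nY_n$ and $H=\bigoplus_{y\in Y}H_y$,
where $H_y=\bbC^{m_n}$ for $y\in Y_n$. Let $\tau=\bigoplus_y\tau_y$. Flipping the
first digit and shifting the digits cyclically, in either factor, give four
permutations of each $Y_n$ and thus four unitaries on $H$. Let $D_0$ be generated
by the images of these unitaries and of $\tau(F)$. Call two points
\emph{adjacent} if one of the four permutations takes one to the other.

Let $\iota_y\colon H_y\to H$ be the inclusion. For $T\in\cB(H)$ let $T(y)$ be the
normalized trace of $\iota_y^*T\iota_y$. In this section $\|\cdot\|_2$ is the
normalized Hilbert--Schmidt norm. The only intertwiners from $\tau_y$ to $\tau$
are the multiples of $\iota_y$. By property (T) there is a constant $C$ with
\begin{equation}\label{E.scalar}
\|T\iota_y-T(y)\iota_y\|_2\leq C\max_{\gamma\in F}\|[T,\tau(\gamma)]\iota_y\| .
\end{equation}
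If one of the four unitaries $u$ takes $H_y$ to $H_{y'}$, then
\begin{equation}\label{E.slow}
|T(y')-T(y)|\leq\|[T,u]\iota_y\| .
\end{equation}
It follows that $T\mapsto(T(y))_y$ induces a *-homomorphism
\[
\Lambda\colon D_0'\cap\cQ\to\ell^\infty(Y)/c_0(Y).
\]
For functions in its range, the differences between the values at adjacent points
tend to $0$.

\subsection{The twist}
Fix $D$. Choose contractions $x_1,x_2,\dots$ that generate $E=\pi^{-1}(D)$,
starting with the unitaries used to define $D_0$. For $n\geq1$ put
\[
\ell=\lceil n^{3/4}\rceil,\qquad \nu=\lceil n^{2/3}\rceil,\qquad
\lambda=2\pi\nu/\ell .
\]
Let $S_0\subseteq H$ be a finite-dimensional subspace and $\mathcal X$ a
self-adjoint set of at most $2n+2$ contractions. Put
$S_{i+1}=S_i+\sum_{x\in\mathcal X}xS_i$. The \emph{distance operator} of
$(S_0,\mathcal X)$ is the sum $h$ of the projections onto $S_i^\perp$, for
$i<\ell$. Each $x\in\mathcal X$ is tridiagonal with respect to the eigenspaces of
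$h$. Hence
\begin{equation}\label{E.distance}
\|[h,x]\|\leq2,\qquad \|[e^{\mathrm is\lambda h},x]\|\leq2\lambda
\quad(0\leq s\leq1).
\end{equation}
The operator $e^{\mathrm i\lambda h}-1$ is supported on $S_{\ell-1}\ominus S_0$,
and $\dim S_{\ell-1}\leq(2n+3)^\ell\dim S_0$.

For $a,c\in X_n$ there is a path $a=a_0,a_1,\dots,a_{2n}=a+c$, obtained by
alternately adding the next digit of $c$ to the first digit and shifting. For
fixed $c$, each map $a\mapsto a_i$ is a bijection.

We proceed in stages $k=1,2,\dots$. At stage $k$ a finite-dimensional subspace
$L_k\subseteq H$ is given, with $L_1=0$. Choose a large $n=n_k>n_{k-1}$ such that
$\dim L_k\leq m_n/k$ and $\lambda\leq2^{-k}$. For $c,a',c'\in X_n$ let $(a_i)$ be
the path from $0$ to $c$, let $(a'_j)$ be the path from $a'$ to $a'+c'$, and put
$y(i,j)=(a_i,a'_j)\in Y_n$. Let $\mathcal X=\{x_i,x_i^*:i\leq n\}$. Let $h_1$ and
$h_2$ be the distance operators of
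\[
\Bigl(L_k+\sum_{a\in X_n}H_{(0,a)},\ \mathcal X\Bigr)\quad\text{and}\quad
\Bigl(L_k+\sum_iH_{y(i,0)},\ \mathcal X\cup\{e^{\pm\mathrm i\lambda h_1}\}\Bigr),
\]
and let $e_1,e_2$ be the projections onto the corresponding spaces $S_{\ell-1}$.

Choose $c,a',c'$ independently and uniformly at random. The projection $e_1$ does
not depend on them, and $y(2n,j)$ is uniformly distributed in $Y_n$. The
projection $e_2$ depends only on $c$ and $a'$, and given these, $y(i,2n)$ is
uniformly distributed in $\{a_i\}\times X_n$. By the dimension bound, each of
$e_1(y(2n,j))$ and $e_2(y(i,2n))$ has expectation at most
$(2n+2)(2n+3)^\ell2^{-n}$. If $n$ is large enough, we can therefore fix $c,a',c'$
so that all these $4n+2$ numbers are at most $1/\nu$.

For $r=1,2$ and $y\in Y_n$ put $g_r(y)=\nu h_r(y)/\ell\in[0,\nu]$. Since
$h_r\geq\ell(1-e_r)$, for all $i$ and $j$ we have
\begin{equation}\label{E.boundary}
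\begin{aligned}
g_1(y(0,j))&=0,&\qquad g_1(y(2n,j))&\geq\nu-1,\\
g_2(y(i,0))&=0,& g_2(y(i,2n))&\geq\nu-1 .
\end{aligned}
\end{equation}
By \eqref{E.slow} and \eqref{E.distance}, the values of $g_r$ at adjacent points
differ by at most $2\nu/\ell$. Put $U_{r,k}=e^{\mathrm i\lambda h_r}$. To finish
the stage, let $L_{k+1}$ be spanned by the ranges of $e_1$ and $e_2$ and all $H_y$
with $y\in\bigcup_{i\leq n}Y_i$.

Each $U_{r,k}-1$ is supported on $L_{k+1}\ominus L_k$, so
$U_r=1+\sum_k(U_{r,k}-1)$ is a unitary. Define norm-continuous paths $U_r(t)$,
starting at $U_r$, by removing the stages one at a time. On $[2k-2,2k-1]$ deform
the factor $U_{2,k}$ to $1$ along $e^{\mathrm is\lambda(h_2-\ell)}$. On
$[2k-1,2k]$ do the same for $U_{1,k}$. These deformations take place inside
$L_{k+1}$, so $\pi(U_r(t))$ does not depend on $t$. By \eqref{E.distance} and
$\lambda\leq2^{-k}$, the paths define commuting unitaries in
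\[
C_b([0,\infty),\cB(H))/C_0([0,\infty),\cK)
\]
that also commute with $E$. For $t\geq2k-2$ they act on $L_k$ as scalars, at least
one of which is $1$.

Identify $\bbC P^1$ with the rank one projections in $M_2$. Fix a smooth map
$b\colon\bbT^2\to\bbC P^1$ of degree one such that $b(z,1)=b(1,z)=1\oplus0$ for
all $z$. Apply $b$ to the two commuting unitaries, and represent the resulting
projection by a path $P_t\in M_2(\cB(H))$. Then $\varphi_t(x)=P_t(x\oplus x)$ is
an asymptotic lifting of $\theta\circ\pi$, where
\[
\theta(d)=b(\pi(U_1),\pi(U_2))\,(d\oplus d)\in M_2(\cQ)\cong\cQ .
\]
For compact $x$ we have $\varphi_t(x)\to x\oplus0$, so the multiplicity is one.
The map $\theta$ is injective, because $b$ is a full projection in
$M_2(C(\bbT^2))$ and $\pi(U_1)$, $\pi(U_2)$ commute with $D$.

\begin{proof}[Proof of Theorem~\ref{T.example}]
It remains to show that $\theta|_{D_0}$ is not equivalent to the inclusion.
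Otherwise there is a column $w$, with two entries in $D_0'\cap\cQ$, such that
$w^*w=1$ and $ww^*=b(\pi(U_1),\pi(U_2))$.

Let $y\in Y_{n_k}$. The later stages do not contribute to $U_r(y)$, and the
earlier ones contribute at most $2\dim L_k/m_{n_k}\leq2/k$. By \eqref{E.scalar}
we have $\|(h_r-h_r(y))\iota_y\|_2\leq2C$. Hence
\[
|U_r(y)-e^{2\pi\mathrm ig_r(y)}|\leq2/k+2C\lambda .
\]
Write $\tilde b(s,t)=b(e^{2\pi\mathrm is},e^{2\pi\mathrm it})$ and $g=(g_1,g_2)$.
Applying $\Lambda$ to $w$, we obtain vectors $W(y)\in\bbC^2$ such that
$W(y)W(y)^*-\tilde b(g(y))$, as well as $W(y)-W(y')$ for adjacent $y,y'$, tend to
$0$ uniformly on $Y_{n_k}$ as $k\to\infty$.

Let $n=n_k$. Regard $g$ and $W$ as functions of $(i,j)$, and extend them
piecewise affinely to the triangulated square $\Sigma=[0,2n]^2$. For large $k$ we
can normalize $\tilde b(g)W$ to a piecewise smooth map $Z\colon\Sigma\to S^3$ with
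$ZZ^*=\tilde b\circ g$. The derivatives of $Z$ and $g$ are bounded independently
of $k$.

Let $\omega$ be the area form on $\bbC P^1$ with total area one. Its pullback to
$S^3$ is $d\alpha$ for a smooth 1-form $\alpha$. Since $b$ has degree one,
$\tilde b^*\omega=ds\wedge dt+d\alpha'$ for a smooth periodic 1-form $\alpha'$.
By Stokes' theorem,
\[
\int_{\partial\Sigma}g_1\,dg_2
=\int_{\partial\Sigma}Z^*\alpha-\int_{\partial\Sigma}g^*\alpha'=O(n).
\]
We now compute the left-hand side from \eqref{E.boundary}. The sides $i=0$ and
$j=0$ contribute nothing. The side $j=2n$ contributes $O(n)$, as one sees by
integrating $g_1\,d(g_2-\nu)$ by parts. The side $i=2n$ contributes
$\nu^2+O(n)$. Thus $n^{4/3}\leq\nu^2=O(n)$, which fails for large $k$.
\end{proof}

\section{Concluding remarks}\label{S.Concluding}

Theorem~\ref{T.example} does not answer Higson's question, since its twists are
defined only on separable subalgebras. The liftings of Theorem~\ref{T.lift} are
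defined everywhere, and they might carry more information.

\begin{question}[Higson, see \cite{Fa26}]
Is every automorphism of $\cQ$ implemented by a unitary on each separable
subalgebra?
\end{question}

Exactness was used twice in the proof of the lifting theorem: to obtain
\eqref{E.upgrade}, and to show that the projections $r_j$ vanish.

\begin{question}
Is Theorem~\ref{T.lift} true for every stable $B$?
\end{question}

By Lemma~\ref{L.homotopy}, the conclusion of Theorem~\ref{T.homotopy}\,(1) holds
whenever the asymptotic morphism from $A_0$ to $B$ constructed in \S\ref{S.lift}
is equivalent to a *-homomorphism. We verified this only in cases in which all
asymptotic morphisms have this property.

\begin{question}
Let $A_0$ be separable and unital, and let $B$ be stable and exact. Is every
*-homomorphism $Q(A_0\otimes\cK)\to Q(B)$ homotopic to a standard one?
\end{question}

\end{document}
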